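\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\A{\mathcal{A}}
\newcommand\K{\mathbb{K}}
\newcommand\pp{\mathfrak{p}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\hgt}{ht}

\title{Alternants and a Polynomial-time Test for Freeness of Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\A$ be a central arrangement of $n$ hyperplanes in an $\ell$-dimensional vector space.
When $\A$ is graphical or $\psi$-graphical, an elimination ordering decides its freeness and supplies a basis for its logarithmic derivations.
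We obtain a test and a basis formula for all arrangements and multiarrangements, in every rank and every characteristic.
We attach to $\A$ certain $n\times n$ determinants of Vandermonde type, and show that $\A$ is free exactly when one of them is a prescribed product of linear forms.
In that case a basis is given by quotients of two determinants.
It follows that freeness can be decided in deterministic polynomial time.
We also obtain a uniform basis for the extended Shi arrangements of all types, and a randomized polynomial-time test for homogeneous free divisors.
\end{abstract}

{\footnotesize {\it Keywords:}
Hyperplane arrangement, Free arrangement, Multiarrangement, Alternant, Polynomial-time algorithm, Shi arrangement, Free divisor
}

{\footnotesize {\it 2020 MSC:} 52C35, 32S22, 13N15, 15A15, 68W30}

\section{Introduction}\label{sec:intro}
Fix a field $\K$, put $V=\K^{\ell}$ and $S=\K[x_1,\dots,x_\ell]$, and write $\partial_j=\partial/\partial x_j$.
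An \textbf{arrangement} $\A$ is a finite set of linear hyperplanes $H=\ker\alpha_H$ in $V$.
Its \textbf{module of logarithmic derivations} is
\[
D(\A)\coloneqq\Bigl\{\theta\in\bigoplus_{j=1}^{\ell}S\partial_j \Bigm| \theta(\alpha_H)\in\alpha_HS \text{ for all } H\in\A\Bigr\}.
\]
The arrangement is \textbf{free} if this module is free, and the degrees of the coefficients of a homogeneous basis are then its \textbf{exponents}.
Let $L_2(\A)$ be the set of intersections of codimension two.
For $X\in L_2(\A)$ let $\A_X$ be the set of hyperplanes of $\A$ containing $X$, and put
\[
b_2(\A)\coloneqq\sum_{X\in L_2(\A)}(|\A_X|-1).
\]

A graphical arrangement is free exactly when its graph is chordal (see \cite{ER}).
Stanley \cite{Stanley} attached to a graph $G$ with finite sets $\psi(i)\subseteq\K$ on its vertices the \textbf{$\psi$-graphical arrangement} $\A_{G,\psi}$.
Its hyperplanes are $z=0$, $x_i=x_j$ for the edges $\{i,j\}$, and $x_i=az$ for $a\in\psi(i)$.
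A \textbf{weighted elimination ordering} is an ordering of the vertices in which the earlier neighbors of each vertex $v$ form a clique and have weights containing $\psi(v)$.

\begin{theorem}[Suyama--Tsujie \cite{ST}]
The arrangement $\A_{G,\psi}$ is free if and only if $(G,\psi)$ admits a weighted elimination ordering.
Such an ordering determines an explicit basis for $D(\A_{G,\psi})$.
\end{theorem}

This theorem answers two questions for one class: how to recognize a free arrangement efficiently, and how to write down a basis.
We answer both for all arrangements.

A general answer cannot use the intersection lattice alone.
Terao's conjecture that the lattice determines freeness holds for at most $18$ lines in the complex projective plane \cite{AS}, but Tsujie \cite{Tsujie} has disproved it over $\mathbb{F}_{121}$.
The criteria of Yoshinaga \cite{Y04,Y05} and Abe--Yoshinaga \cite{AY} apply to every arrangement.
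They reduce the question to the freeness of a multiarrangement of rank one less, which is automatic only when $\A$ has rank at most three.
A direct computation of $D(\A)$ works with polynomials of degree up to $n=|\A|$ in $\ell$ variables, and the space of these has exponentially large dimension.
We know of no earlier test whose cost is polynomial in both $n$ and $\ell$.

Freeness and exponents are unaffected by extending the field, so we assume that $\K$ is infinite, except in Theorem \ref{thm:algo}.
Choose a point $p$ on no hyperplane of $\A$, and scale the linear forms so that
\[
\alpha_H=a_{H,1}x_1+\dots+a_{H,\ell}x_\ell,\qquad \alpha_H(p)=1 .
\]
For $1\le j\le \ell$ and $k\ge0$ consider the column vector
\[
w_{j,k}\coloneqq\bigl(a_{H,j}\,\alpha_H^{\,k}\bigr)_{H\in\A}\in S^{n}.
\]
Let $d=(d_1,\dots,d_\ell)$ be a tuple of nonnegative integers with sum $n$.
Let $W_d$ be the $n\times n$ matrix whose columns are the $w_{j,k}$ with $k<d_j$.
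We call $\Delta_d\coloneqq\det W_d$ an \textbf{alternant} of $\A$, and we put $\sigma_2(d)\coloneqq\sum_{i<j}d_id_j$.
For $X\in L_2(\A)$ let $\beta_X$ be a nonzero linear form vanishing on $X$ and at $p$, and define
\[
\Pi\coloneqq\prod_{X\in L_2(\A)}\beta_X^{\binom{|\A_X|-1}{2}} .
\]

A point $q\in V$ is \textbf{separating} if the scalars $\alpha_H(q)$ are pairwise distinct.
List the pairs $(j,k)$ by increasing $k$, and for equal $k$ by increasing $j$.
Call $(j,k)$ a \textbf{pivot} if $w_{j,k}(q)$ is not a linear combination of the preceding vectors.
Let $e_j$ be the number of pivots with first entry $j$, and put $e(q)\coloneqq(e_1,\dots,e_\ell)$.

Our main results are the following three theorems.

\begin{theorem}\label{thm:main}
Every separating point $q$ satisfies $\sigma_2(e(q))\le b_2(\A)$, and the following are equivalent:
\begin{enumerate}
\item $\A$ is free.
\item $\Delta_d\ne0$ for some $d$ with $\sigma_2(d)=b_2(\A)$.
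\item $\Delta_d=c\,\Pi$ for some $d$ and some $c\in\K^{\times}$.
\item $\sigma_2(e(q))=b_2(\A)$ for some separating point $q$.
\item $\sigma_2(e(q))=b_2(\A)$ for every separating point $q$.
\end{enumerate}
When they hold, $e(q)$ and any $d$ as in (2) or (3) are the exponents of $\A$, up to order.
\end{theorem}

\begin{theorem}\label{thm:basis}
Suppose that $\Delta_d=c\,\Pi$ with $c\in\K^{\times}$.
Put $\epsilon_{j,0}=\partial_j$ and $\epsilon_{j,k}=0$ for $k>0$, and let $\epsilon$ be the row $(\epsilon_{j,k})_{k<d_j}$.
Then
\[
\theta_i\coloneqq\frac{1}{\Delta_d}\det\begin{pmatrix}W_d& w_{i,d_i}\\ \epsilon&\epsilon_{i,d_i}\end{pmatrix}\qquad(1\le i\le\ell)
\]
has homogeneous polynomial coefficients of degree $d_i$, and $\theta_1,\dots,\theta_\ell$ form a basis for $D(\A)$.
\end{theorem}

\begin{theorem}\label{thm:algo}
Suppose that $n^2+1$ distinct elements of $\K$ are given.
A deterministic algorithm decides whether $\A$ is free, and if so finds the exponents, in $O(\ell n^3+n^4)$ field operations.
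The basis in Theorem \ref{thm:basis} can be evaluated at any point of $V$ in polynomially many operations.
Over $\mathbb{Q}$ and over finite fields, freeness is decidable in time polynomial in the size of the input.
\end{theorem}

We prove all three theorems for multiarrangements, with $n$ replaced by the sum of the multiplicities.

The closest earlier work is as follows.
The tuple $e(q)$ is the splitting type of the logarithmic sheaf on the line through $p$ and $q$.
The inequality in Theorem \ref{thm:main} and the equivalence $(1)\Leftrightarrow(4)$ are therefore an explicit form of the splitting criterion of Elencwajg--Forster \cite{EF} and Bertone--Roggero \cite{BR}, and are close to \cite{AY}.
For line arrangements, the splitting type was related to interpolation in \cite{FV,CHMN}; it is not a lattice invariant \cite{GT}.
Wakefield and Yuzvinsky \cite{WY} used determinants to find exponents in rank two.
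Pivots and bordered determinants are standard in vector interpolation in one variable \cite{Popov,BL}.
What we add is the factorization of the alternant in arbitrary rank, the basis formula that results from it, and the complexity bounds.
The proofs are elementary and do not use the splitting criterion.
We do not settle Terao's conjecture in characteristic zero.

Section \ref{sec:alt} defines alternants of multiarrangements and studies the pivots.
Section \ref{sec:local} shows that $\Pi$ divides every maximal minor, which is the key step.
Section \ref{sec:basis} proves Theorem \ref{thm:basis}, and Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:algo}.
Section \ref{sec:equal} contains applications to Shi arrangements and to Terao's conjecture.
Section \ref{sec:div} extends the basis formula and the test to homogeneous divisors.

\section{Alternants of a multiarrangement}\label{sec:alt}
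A \textbf{multiarrangement} $(\A,m)$ is an arrangement with a positive integer $m_H$ for each $H\in\A$.
The module $D(\A,m)$ is defined by the conditions $\theta(\alpha_H)\in\alpha_H^{m_H}S$.
From now on $n\coloneqq\sum_Hm_H$ and $Q\coloneqq\prod_H\alpha_H^{m_H}$.
An arrangement is the case where every $m_H$ is $1$.

\begin{theorem}[Saito \cite{Saito}, Ziegler \cite{Ziegler}]\label{thm:saito}
Elements $\theta_1,\dots,\theta_\ell$ of $D(\A,m)$ form a basis if and only if $\det(\theta_i(x_j))\in\K^{\times}Q$.
Every multiarrangement of rank at most two is free.
\end{theorem}

Let $t$ be a new variable.
For $F=\sum_jF_j\partial_j$ with $F_j\in S[t]$, put $F(\alpha_H)\coloneqq\sum_ja_{H,j}F_j$ and expand
\[
F(\alpha_H)=\sum_{s\ge0}\rho_{H,s}(F)\,(t-\alpha_H)^s,\qquad \rho_{H,s}(F)\in S .
\]
The maps $\rho_{H,s}$ with $s<m_H$ are the components of an $S$-linear map
\[
\rho\colon\bigoplus_{j=1}^{\ell} S[t]\partial_j\longrightarrow S^n .
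\]
Thus $\rho(F)=0$ exactly when $(t-\alpha_H)^{m_H}$ divides $F(\alpha_H)$ for every $H$.

Define $w_{j,k}\coloneqq\rho(t^k\partial_j)$.
Its entry in row $(H,s)$ is $\binom{k}{s}a_{H,j}\alpha_H^{k-s}$, read as $0$ when $s>k$.
For an arrangement this is the vector of Section \ref{sec:intro}.
We define $W_d$, $\Delta_d$, the pivots and $e(q)$ from these vectors as before.

Each entry in row $(H,s)$ and column $(j,k)$ is zero or homogeneous of degree $k-s$.
So every $n\times n$ minor is zero or homogeneous.
Since $\sum_j\binom{d_j}{2}=\binom n2-\sigma_2(d)$, a nonzero alternant has degree
\begin{equation}\label{eq:degDelta}
\deg\Delta_d=\binom n2-\sum_H\binom{m_H}{2}-\sigma_2(d).
\end{equation}

Fix a separating point $q$ and put $u_H\coloneqq\alpha_H(q)$.
Evaluating at $q$ turns $\rho$ into the $\K[t]$-linear map
\[
\rho_q\colon\bigoplus_j\K[t]\partial_j\longrightarrow\bigoplus_{H\in\A}\K[t]\big/\bigl((t-u_H)^{m_H}\bigr),\qquad f\longmapsto(f(\alpha_H))_H,
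\]
written in the bases $(t-u_H)^s$.
Let $M_q$ be its kernel.
We order the monomials $t^k\partial_j$ in the same way as the pairs $(j,k)$.

\begin{lemma}\label{lem:pivot}
The map $\rho_q$ is surjective, and the pivots are the pairs $(j,k)$ with $k<e_j$.
In particular $\sum_je_j=n$ and $\Delta_{e(q)}(q)\ne0$.
The restriction of $\rho_q$ to the elements of degree less than $k$ in $t$ has rank $\sum_j\min(e_j,k)$.
\end{lemma}
\begin{proof}
Each component of $\rho_q$ is surjective because $\alpha_H\ne0$.
The $u_H$ are distinct, so $\rho_q$ is surjective by the Chinese remainder theorem.

A pair $(j,k)$ is not a pivot if and only if $M_q$ contains an element with largest monomial $t^k\partial_j$.
Multiplying that element by $t$ shows that $(j,k+1)$ is not a pivot either.
This gives the description of the pivots.
The other assertions follow, since the pivot columns in any initial segment of the list form a basis for the span of that segment.
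\end{proof}

\begin{lemma}\label{lem:free}
If $(\A,m)$ is free with exponents $d_1,\dots,d_\ell$, then $e(q)$ is a permutation of $(d_1,\dots,d_\ell)$.
\end{lemma}
\begin{proof}
Let $\theta_1,\dots,\theta_\ell$ be a homogeneous basis, and obtain $f_i$ from $\theta_i$ by evaluating its coefficients at $q-tp$.
Since $\alpha_H(q-tp)=u_H-t$, we have $f_i\in M_q$.
By Theorem \ref{thm:saito}, the determinant of the $f_i$ is a nonzero multiple of $\prod_H(u_H-t)^{m_H}$.
Hence they generate a submodule of codimension $n$ over $\K$.
By Lemma \ref{lem:pivot} this submodule is $M_q$.

The coefficient of $t^{d_i}$ in $f_i$ is $(-1)^{d_i}\theta_i(p)$.
These vectors are linearly independent because $Q(p)=1$.
Therefore $\sum_ig_if_i$ has degree $\max_i(\deg g_i+d_i)$ for $g_i\in\K[t]$ not all zero.
The elements of $M_q$ of degree less than $k$ thus form a space of dimension $\sum_i\max(k-d_i,0)$.
Lemma \ref{lem:pivot} now gives $\sum_j\min(e_j,k)=\sum_i\min(d_i,k)$ for every $k$, which proves the claim.
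\end{proof}

\section{Relation to the localizations of rank two}\label{sec:local}
For $X\in L_2(\A)$ the multiarrangement $(\A_X,m|_{\A_X})$ is free, say with exponents $(d_1^X,d_2^X,0,\dots,0)$.
Define
\[
b_2(\A,m)\coloneqq\sum_Xd_1^Xd_2^X,\qquad
\nu_X\coloneqq\binom{d_1^X}{2}+\binom{d_2^X}{2}-\sum_{H\in\A_X}\binom{m_H}{2},
\]
and $\Pi\coloneqq\prod_X\beta_X^{\nu_X}$.
For an arrangement we have $\{d_1^X,d_2^X\}=\{1,|\A_X|-1\}$, so these definitions extend those of Section \ref{sec:intro}.

The sum $d_1^X+d_2^X$ equals $\sum_{H\in\A_X}m_H$.
Hence $\nu_X+d_1^Xd_2^X$ is the sum of $m_Hm_{H'}$ over the two-element subsets $\{H,H'\}$ of $\A_X$.
Each two-element subset of $\A$ lies in exactly one $\A_X$, so
\begin{equation}\label{eq:degPi}
\sum_X\nu_X=\binom n2-\sum_H\binom{m_H}{2}-b_2(\A,m).
\end{equation}

The second assertion of the next lemma is due to Terao \cite{Terao} for arrangements and to Abe--Terao--Wakefield \cite{ATW} in general.
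We include a proof that works over any field.

\begin{lemma}\label{lem:b2}
Every $\nu_X$ is nonnegative.
If $(\A,m)$ is free with exponents $d$, then $\sigma_2(d)=b_2(\A,m)$.
\end{lemma}
\begin{proof}
Define the graded module $C$ by the exact sequence
\[
0\longrightarrow D(\A,m)\longrightarrow S^{\ell}\longrightarrow\bigoplus_HS/(\alpha_H^{m_H})\longrightarrow C\longrightarrow0,
\]
where the middle map sends $\theta$ to $(\theta(\alpha_H))_H$.
This map is surjective at any prime containing at most one $\alpha_H$.
So $C$ is supported on the union of the $X\in L_2(\A)$.
Let $\lambda_X$ be the length of $C$ at the ideal of $X$.
Summands with $H\notin\A_X$ vanish at that ideal, so $\lambda_X$ is the same for $\A$ and for $\A_X$.
By additivity of multiplicities,
\[
(1-T)^{\ell}\Hilb(C,T)\equiv\Bigl(\sum_X\lambda_X\Bigr)(1-T)^2\pmod{(1-T)^3}.
\]

If $(\A,m)$ is free with exponents $d$, the left side equals $\sum_iT^{d_i}-\ell+\sum_H(1-T^{m_H})$.
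Comparing coefficients of $(1-T)^2$ gives
\[
\sum_X\lambda_X=\sum_i\binom{d_i}{2}-\sum_H\binom{m_H}{2}.
\]
Applied to $\A_X$, which is always free, this formula shows that $\nu_X=\lambda_X\ge0$.
Applied to $\A$ and combined with \eqref{eq:degPi}, it gives $\sigma_2(d)=b_2(\A,m)$.
\end{proof}

Thus $\Pi$ is a polynomial.
The following holds whether or not $(\A,m)$ is free.

\begin{proposition}\label{prop:div}
The determinant of any $n$ of the vectors $w_{j,k}$ is divisible by $\Pi$.
\end{proposition}
\begin{proof}
Let $W$ be the matrix formed by these vectors.
Fix $X\in L_2(\A)$, put $\beta=\beta_X$, and let $\alpha$ be one of the forms $\alpha_H$ with $H\in\A_X$.
Because of the normalization at $p$, we can write
\[
\alpha_H=\alpha+c_H\beta\qquad(H\in\A_X)
\]
with distinct $c_H\in\K$.
We will perform operations on the rows $(H,s)$ with $H\in\A_X$.

Let $\tau$ be a variable.
For $H\in\A_X$ and $s<m_H$, let $\mu_{H,s}$ be the linear functional on $\K[\tau]^2$ that sends $(g,h)$ to the coefficient of $(\tau-c_H)^s$ in $g+c_Hh$.
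Consider the multiarrangement in $\K^2$ with forms $y_1+c_Hy_2$ and multiplicities $m_H$.
It has exponents $(d_1^X,d_2^X)$, and the $\mu_{H,s}$ are the components of its map $\rho_q$ for $p=(1,0)$ and $q=(0,1)$.
By Lemma \ref{lem:pivot} they are linearly independent.

Let $\Lambda$ be their span, and let $\Lambda_r\subseteq\Lambda$ consist of the functionals that vanish on all pairs of degree less than $r$.
Lemmas \ref{lem:pivot} and \ref{lem:free} give
\[
\dim\Lambda_r=\max(d_1^X-r,0)+\max(d_2^X-r,0).
\]
Choose a basis of $\Lambda$ that contains a basis of every $\Lambda_r$.
Call the largest $r$ with $\mu\in\Lambda_r$ the level of a basis element $\mu$.
The levels add up to
\[
\sum_{r\ge1}\dim\Lambda_r=\binom{d_1^X}{2}+\binom{d_2^X}{2}.
\]
Extend all these functionals $S$-linearly to $S[\tau]^2$.

Now take a column $w_{j,k}$ of $W$, and set
\[
g=\partial_j(\alpha)\,(\alpha+\beta\tau)^k,\qquad h=\partial_j(\beta)\,(\alpha+\beta\tau)^k .
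\]
The substitution $t=\alpha+\beta\tau$ sends $a_{H,j}t^k$ to $g+c_Hh$, and sends $t-\alpha_H$ to $\beta(\tau-c_H)$.
Therefore
\[
\beta^s\rho_{H,s}(t^k\partial_j)=\mu_{H,s}(g,h).
\]
The coefficients of $\tau^i$ in $g$ and $h$ are divisible by $\beta^i$.
So $\mu(g,h)$ is divisible by $\beta^r$ whenever $\mu\in\Lambda_r$.

Multiply each row $(H,s)$ with $H\in\A_X$ by $\beta^s$.
Then pass from the $\mu_{H,s}$ to the chosen basis of $\Lambda$ by invertible row operations over $\K$.
The first step multiplies $\det W$ by $\beta$ to the power $\sum_{H\in\A_X}\binom{m_H}{2}$.
After the second step, a row of level $r$ is divisible by $\beta^r$.
It follows that $\beta^{\nu_X}$ divides $\det W$.

Finally, several flats $X$ may have $\beta_X$ proportional to the same form $\beta$.
For such a flat, $X=H\cap\ker\beta$ for every $H\in\A_X$, so the sets $\A_X$ are pairwise disjoint.
The operations above then involve disjoint sets of rows and can be carried out together.
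Hence $\det W$ is divisible by $\beta$ to the sum of the corresponding $\nu_X$.
Nonproportional linear forms are coprime, so $\Pi$ divides $\det W$.
\end{proof}

By \eqref{eq:degDelta} and \eqref{eq:degPi}, we obtain the following.

\begin{corollary}\label{cor:quot}
If $\Delta_d\ne0$, then $\Delta_d/\Pi$ is a homogeneous polynomial of degree $b_2(\A,m)-\sigma_2(d)$.
\end{corollary}

\section{Basis construction}\label{sec:basis}
\begin{proof}[Proof of Theorem \ref{thm:basis}]
Since $\Delta_d\ne0$, there are unique rational functions $c^{\,i}_{j,k}$ such that
\begin{equation}\label{eq:cramer}
w_{i,d_i}=\sum_{j=1}^{\ell}\sum_{k<d_j}c^{\,i}_{j,k}\,w_{j,k}.
\end{equation}
By Cramer's rule, $c^{\,i}_{j,k}$ is a determinant of $n$ of the column vectors, divided by $\Delta_d=c\,\Pi$.
Proposition \ref{prop:div} shows that it is a polynomial.
It is zero or homogeneous of degree $d_i-k$.
Put
\begin{equation}\label{eq:F}
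F_i\coloneqq t^{d_i}\partial_i-\sum_{j=1}^{\ell}\sum_{k<d_j}c^{\,i}_{j,k}\,t^k\partial_j .
\end{equation}

In the bordered matrix, subtract from the last column the combination \eqref{eq:cramer} of the other columns.
Only the corner entry of that column survives, and it equals $F_i|_{t=0}$.
Thus $\theta_i=F_i|_{t=0}$, and its coefficients are homogeneous polynomials of degree $d_i$.

Equation \eqref{eq:cramer} says that $\rho(F_i)=0$.
So $(t-\alpha_H)^{m_H}$ divides $F_i(\alpha_H)$ in $S[t]$.
Setting $t=0$ gives $\theta_i\in D(\A,m)$.

Let $\Phi$ be the $\ell\times\ell$ matrix whose $i$th column lists the coefficients of $F_i$.
In row $j$, the diagonal entry is monic of degree $d_j$ in $t$, and the other entries have smaller degree.
Hence $\det\Phi$ is monic of degree $n$ in $t$.
For each $H$, the combination of the rows with coefficients $a_{H,j}$ is divisible by $(t-\alpha_H)^{m_H}$, and these coefficients are constants that are not all zero.
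So $(t-\alpha_H)^{m_H}$ divides $\det\Phi$.
These factors are pairwise coprime in $S[t]$, and therefore
\[
\det\Phi=\prod_{H\in\A}(t-\alpha_H)^{m_H}.
\]
At $t=0$ we obtain $\det(\theta_i(x_j))=(-1)^nQ$.
By Theorem \ref{thm:saito}, the $\theta_i$ form a basis.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:algo}}\label{sec:proof}
We continue to work with a multiarrangement, and write $b_2=b_2(\A,m)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:pivot}, $\Delta_{e(q)}\ne0$ for every separating $q$.
With Corollary \ref{cor:quot}, this gives the inequality $\sigma_2(e(q))\le b_2$.
It also gives $(4)\Rightarrow(2)$.
Corollary \ref{cor:quot} shows that (2) and (3) hold for the same tuples $d$.
Theorem \ref{thm:basis} gives $(3)\Rightarrow(1)$ and identifies $d$ with the exponents.
Lemmas \ref{lem:free} and \ref{lem:b2} give $(1)\Rightarrow(5)$ and identify $e(q)$ with the exponents.
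Separating points exist because $\K$ is infinite, so $(5)\Rightarrow(4)$.
\end{proof}

\begin{example}
Let $G$ be a single edge with $\psi(1)=\{a\}$ and $\psi(2)=\{b\}$.
Then $\A_{G,\psi}$ consists of four planes and has rank three.
Every $e_j$ is positive, so $e(q)$ is a permutation of $(1,1,2)$ and $\sigma_2(e(q))=5$.
We have $b_2=5$ if $a=b$, and $b_2=6$ otherwise.
Thus $\A_{G,\psi}$ is free exactly when $a=b$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:algo}]
We count zero tests as field operations.
The algorithm has four steps.

\emph{Step 1: find $p$ and $q$.}
Given $r$ nonzero linear forms, we can find a point where none of them vanishes by choosing its coordinates in turn.
A form whose last nonzero coefficient is the $j$th excludes exactly one value of the $j$th coordinate.
So a list of $r+1$ field elements suffices, and the cost is $O(\ell r+r^2)$.
Apply this to the forms $\alpha_H$ to find $p$, and rescale them.
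Then apply it to the differences $\alpha_H-\alpha_{H'}$ to find $q$.
The total cost is $O(\ell n^2+n^4)$.

\emph{Step 2: compute $b_2$.}
Testing all triples of forms for linear dependence yields the sets $\A_X$ in $O(\ell n^3)$ operations.
For an arrangement this gives $b_2$.
For a multiarrangement, Lemma \ref{lem:free} lets us find $(d_1^X,d_2^X)$ from the pivots of the plane multiarrangement used in the proof of Proposition \ref{prop:div}.
This costs $O(n_X^3)$, where $n_X=\sum_{H\in\A_X}m_H$.
Each hyperplane contains fewer than $n$ of the flats $X$, so $\sum_Xn_X\le n^2$ and $\sum_Xn_X^3\le n^4$.

\emph{Step 3: compute $e(q)$.}
Every pivot $(j,k)$ has $k<n$.
So it suffices to run Gaussian elimination on the $\ell n$ vectors $w_{j,k}(q)\in\K^n$ with $k<n$.
This costs $O(\ell n^3)$.

\emph{Step 4: compare.}
Declare $(\A,m)$ free, with exponents $e(q)$, if and only if $\sigma_2(e(q))=b_2$.
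This is correct by Theorem \ref{thm:main}, applied over the algebraic closure of $\K$.

Suppose that $(\A,m)$ is free, and put $d=e(q)$.
At a point where $\Pi$ does not vanish, the values of the $\theta_i$ are found by solving \eqref{eq:cramer}.
Now let $v\in V$ be arbitrary.
Each $\beta_X$ is proportional to a difference $\alpha_H-\alpha_{H'}$, so $\beta_X(q)\ne0$.
Hence $\Pi(v+sq)$ vanishes for at most $\binom n2$ values of $s$.
Our list contains $n+1$ other values.
The coefficients of $\theta_i$ at $v+sq$ are polynomials in $s$ of degree at most $n$, so interpolation gives their values at $s=0$.

Over $\mathbb{Q}$, take the list $0,1,\dots,n^2$.
All matrix entries then have polynomial size, and Gaussian elimination runs in polynomial time \cite{Edmonds}.
Over a finite field with at most $n^2$ elements, first pass to an extension with more than $n^2$ and at most $n^4$ elements.
Such an extension can be constructed by exhaustive search in polynomial time.
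\end{proof}

For multiarrangements the bound is polynomial in the sum of the multiplicities, so these are regarded as written in unary.

\section{Arrangements with exponents $(1,d,\dots,d)$}\label{sec:equal}
In this section every multiplicity is $1$, and $d$ denotes a positive integer.
For these exponents the relevant alternant is known in advance.

\begin{lemma}\label{lem:equal}
Choose coordinates in which $p=(1,0,\dots,0)$.
If $\A$ is free with exponents $(1,d,\dots,d)$, then $e(q)=(1,d,\dots,d)$ for every separating point $q$.
\end{lemma}
\begin{proof}
We have $a_{H,1}=1$ for all $H$, so $(1,0)$ is a pivot.
The pair $(1,1)$ is not a pivot, because $w_{1,1}(q)=\sum_jq_jw_{j,0}(q)$.
Hence $e_1=1$, and Lemma \ref{lem:free} determines the other entries.
\end{proof}

Let $R^+$ be the set of positive roots of an irreducible reduced crystallographic root system, viewed as linear forms on a real vector space $U$.
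Let $h$ be the Coxeter number and let $k\ge1$.
The cone over the \textbf{extended Shi arrangement} lies in $U\oplus\mathbb{R}$.
Its hyperplanes are $z=0$ and $\alpha=bz$, for $\alpha\in R^+$ and integers $1-k\le b\le k$.
It is free with exponents $(1,kh,\dots,kh)$ by a theorem of Yoshinaga \cite{Y04}.
Explicit bases in type $A$ were found by Suyama--Terao \cite{SuTe} and Suyama--Yoshinaga \cite{SY}.
The following formula covers all types and all $k$.

\begin{corollary}\label{cor:shi}
Let $v_1,\dots,v_r$ be a basis of $U$, and put
\[
\gamma_{\alpha,b}\coloneqq\frac{\alpha-bz}{\hgt(\alpha)/h-b},
\]
where $\hgt(\alpha)$ is the height of $\alpha$.
Let $W$ be the square matrix with entry $\alpha(v_j)\gamma_{\alpha,b}^{\,s}$ in row $(\alpha,b)$ and column $(j,s)$, where $0\le s<kh$.
Let $w_i$ be the column $(\alpha(v_i)\gamma_{\alpha,b}^{\,kh})_{\alpha,b}$.
Let $\epsilon$ be the row with entry $\partial_{v_j}$ in column $(j,0)$ and $0$ elsewhere.
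Then the Euler derivation and
\[
\frac{1}{\det W}\det\begin{pmatrix}W&w_i\\ \epsilon&0\end{pmatrix}\qquad(1\le i\le r)
\]
form a basis for the logarithmic derivations of the cone.
\end{corollary}
\begin{proof}
Let $p$ be the point with $z(p)=1$ and $\alpha(p)=\hgt(\alpha)/h$ for all $\alpha\in R^+$.
Since $0<\hgt(\alpha)<h$, it lies on no hyperplane of the cone.
The normalized forms are $z$ and the $\gamma_{\alpha,b}$.
Use the basis $p,v_1,\dots,v_r$ of $U\oplus\mathbb{R}$.
By Lemma \ref{lem:equal}, Theorem \ref{thm:basis} applies to the tuple $(1,kh,\dots,kh)$.

The relation $w_{1,1}=\sum_jx_jw_{j,0}$ shows that the first basis element is minus the Euler derivation.
In $W_{(1,kh,\dots,kh)}$ and in the other bordered matrices, the row of $z$ has a single nonzero entry, in column $(1,0)$.
Delete that row and that column, and multiply each row $(\alpha,b)$ by $\hgt(\alpha)/h-b$.
This does not change the quotients, and it produces the stated matrices.
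\end{proof}

Next we consider Terao's conjecture.
Let $R$ be a Noetherian domain, and take $n$ linear forms with coefficients in $R$.
Suppose that for every prime $\pp$ they define $n$ distinct hyperplanes over the residue field of $\pp$.
Suppose also that the resulting arrangements $\A_\pp$ all have the same labeled intersection lattice.

\begin{corollary}\label{cor:terao}
Assume that $\A_{(0)}$ is free with exponents $(1,d,\dots,d)$.
\begin{enumerate}
\item The set $Z$ of primes $\pp$ for which $\A_\pp$ is not free is closed, and each of its irreducible components has codimension one.
\item Suppose that $R$ is finitely generated over $\mathbb{Z}$ and has characteristic zero.
Let $\pi$ be a prime number such that $\pi R$ is a prime ideal and $\A_{\pi R}$ is free.
If some $\pp\in Z$ contains $\pi$, then Terao's conjecture is false over $\mathbb{C}$.
\end{enumerate}
\end{corollary}
\begin{proof}
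(1) Treat the coordinates of $p$ and $q$ as variables.
Let $R'$ be obtained from $R[p,q]$ by inverting $p_1$, all $\alpha_H(p)$, and all $\alpha_H(p)\alpha_{H'}(q)-\alpha_{H'}(p)\alpha_H(q)$ with $H\ne H'$.
None of these vanishes modulo a prime $\pp$ of $R$.
Hence $\pp R'$ is a prime lying over $\pp$.
Replace the first standard basis vector by $p$, normalize the forms, and put $c\coloneqq\Delta_{(1,d,\dots,d)}(q)\in R'$.

Let $\pp'$ be a prime of $R'$ lying over $\pp$.
If $\A_\pp$ is free, its exponents are $(1,d,\dots,d)$, since the lattice determines the exponents of a free arrangement \cite[Theorem 4.137]{OT}.
Lemmas \ref{lem:equal} and \ref{lem:pivot} then give $c\notin\pp'$.
Conversely, $b_2(\A_\pp)=b_2(\A_{(0)})=\sigma_2(1,d,\dots,d)$.
So $c\notin\pp'$ implies that $\A_\pp$ is free, by Theorem \ref{thm:main}.

Thus the zero set of $c$ is the preimage of $Z$.
In particular, $Z$ is defined by the coefficients of a numerator of $c$ in $R[p,q]$, and is closed.
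If $\pp$ is minimal in $Z$, then $\pp R'$ is a minimal prime over $c$.
It has height at most one by Krull's principal ideal theorem, and hence so does $\pp$.
Since $(0)\notin Z$, the height of $\pp$ is one.

(2) By (1), $\pp$ contains a prime $\mathfrak{r}\in Z$ of height one.
If $\mathfrak{r}$ contained a prime number, that number would be $\pi$, and then $\mathfrak{r}=\pi R\notin Z$.
So the residue fields of $\mathfrak{r}$ and of $(0)$ are finitely generated over $\mathbb{Q}$, and both embed in $\mathbb{C}$.
The arrangements $\A_{\mathfrak{r}}$ and $\A_{(0)}$ then form a counterexample.
\end{proof}

We do not know a family satisfying the hypotheses of (2).
The example in \cite{Tsujie} has exponents $(1,13,13)$, but it is defined over a cubic number ring in which the prime $11$ has two distinct prime factors.

\section{Characterization of the freeness of homogeneous divisors}\label{sec:div}
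Let $\K$ have characteristic zero, and let $f\in S$ be squarefree and homogeneous of degree $n\ge1$.
We call $f$ \textbf{free} if $D(f)\coloneqq\{\theta\mid\theta(f)\in fS\}$ is a free module.
By Saito's criterion \cite{Saito}, $\ell$ elements of $D(f)$ form a basis if and only if their determinant lies in $\K^{\times}f$.

Choose $p$ with $f(p)\ne0$, and write $\tilde g\coloneqq g(x-tp)\in S[t]$ for $g\in S$.
The leading coefficient of $\tilde f$ in $t$ is the constant $f(-p)$.
So $S[t]/(\tilde f)$ is a free $S$-module with basis $1,t,\dots,t^{n-1}$.
In this section we define
\[
\rho\Bigl(\sum_jF_j\partial_j\Bigr)\coloneqq\sum_jF_j\,\widetilde{\partial_jf}\ \in S[t]/(\tilde f)=S^n,
\qquad w_{j,k}\coloneqq\rho(t^k\partial_j).
\]

Let $E$ be the fraction field of $S$.
The polynomial $\tilde f$ is squarefree, so it is coprime in $E[t]$ to its derivative $-\sum_jp_j\widetilde{\partial_jf}$.
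Hence $\rho$ is surjective over $E$.
As in Lemma \ref{lem:pivot}, the pivots over $E$ are the pairs $(j,k)$ with $k<d_j$, for a tuple $d$ with sum $n$.
For this $d$, define $c^{\,i}_{j,k}\in E$ and $F_i$ by \eqref{eq:cramer} and \eqref{eq:F}.

The first part of the next theorem is an explicit form of the classical fact that a graded module is Cohen--Macaulay exactly when it is free over a Noether normalization.

\begin{theorem}\label{thm:div}
\begin{enumerate}
\item The polynomial $f$ is free if and only if every $c^{\,i}_{j,k}$ is a polynomial.
In that case the derivations $F_i|_{t=0}$ form a basis for $D(f)$.
\item A randomized algorithm decides whether $f$ is free, with error probability less than $1/3$.
It uses a number of field operations and evaluations of $f$ that is polynomial in $n$ and $\ell$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that the $c^{\,i}_{j,k}$ are polynomials.
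Setting $t=0$ in $\rho(F_i)=0$ shows that $F_i|_{t=0}\in D(f)$.
As in Section \ref{sec:basis}, the determinant of the $F_i$ is monic of degree $n$ in $t$.
So they generate a submodule of codimension $n$ in $E[t]^{\ell}$, which must be the kernel of $\rho$.
The quotient is $E[t]/(\tilde f)$, and hence the determinant is $\tilde f/f(-p)$.
Setting $t=0$ and applying Saito's criterion shows that the $F_i|_{t=0}$ form a basis.

Conversely, let $\theta_1,\dots,\theta_\ell$ be a homogeneous basis for $D(f)$, with degrees $\delta_1\le\dots\le\delta_\ell$.
The degrees add up to $n$, and the vectors $\theta_i(p)$ are linearly independent.
Choose a linear form $y$ with $y(p)=1$.
Subtract from each $\theta_i$ suitable constant multiples of the $y^{\delta_i-\delta_j}\theta_j$ with $j<i$.
In this way we can arrange that the last nonzero coordinates of the $\theta_i(p)$ occupy distinct positions.
Renumber the basis so that the position for $\theta_i$ is $i$.

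Let $\tilde\theta_i$ be obtained by substituting $x-tp$ in the coefficients of $\theta_i$.
Then $\rho(\tilde\theta_i)=0$.
The largest monomial of $\tilde\theta_i$ is $t^{\delta_i}\partial_i$, and its coefficient is a nonzero constant.
So no pair $(j,k)$ with $k\ge\delta_j$ is a pivot.
Since there are $n$ pivots, $d=(\delta_1,\dots,\delta_\ell)$.
Division by the $\tilde\theta_i$ reduces any monomial to an $S$-linear combination of the $t^k\partial_j$ with $k<d_j$.
Therefore all $c^{\,i}_{j,k}$ lie in $S$.

(2) Choose the coordinates of three points $p,q,q'$ independently and uniformly from $\{1,\dots,100n^4\}$.
Reject if $f(p)=0$.
Otherwise compute $f$ and its partial derivatives at $q+sq'-tp$, as polynomials in $s$ and $t$.
This can be done by interpolating polynomials of degree at most $n$ in three variables.
Next compute the vectors $w_{j,k}(q+sq')\in\K[s]^n$ for $k\le n$.
Find their pivots over $\K(s)$ and solve \eqref{eq:cramer} over $\K(s)$.
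Accept if there are $n$ pivots and all the solutions lie in $\K[s]$.
The entries have degree less than $2n$, so this takes polynomially many operations.

To bound the error, fix $p$ with $f(p)\ne0$.
The determinant $\Delta_d$ of the pivot columns and the numerators in Cramer's rule are homogeneous, of degree at most $2n^2$.
Every non-pivot column is a combination of earlier pivot columns, with denominators dividing $\Delta_d$.
So if $\Delta_d(q)\ne0$, the algorithm finds the pivots given by $d$ and the restrictions of the $c^{\,i}_{j,k}$ to the line.
In that case it accepts whenever $f$ is free.

If $f$ is not free, some $c^{\,i}_{j,k}$ equals $P/G$, where $P$ and $G$ are coprime forms of degree at most $2n^2$ and $G$ is not constant.
Their common zero set has codimension at least two, so a general projective line misses it.
Hence the resultant in $s$ of $P(q+sq')$ and $G(q+sq')$ is a nonzero polynomial in $(q,q')$, of degree at most $8n^4$.
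If this resultant, $G(q')$ and $\Delta_d(q)$ are all nonzero, the restriction of $P/G$ is not a polynomial and the algorithm rejects.
By the Schwartz--Zippel lemma \cite{Schwartz}, the error probability is at most $(n+12n^4)/(100n^4)<1/3$.
\end{proof}

\end{document}
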